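\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{An inverse theorem for averages along cubes in three directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a bounded function on $\F_p^n\times\F_p^n$ whose average along the cubes with edges in the directions $(1,0)$, $(0,1)$, $(1,1)$ is bounded away from zero. We prove that $f$ correlates with a function
$$u_1(x)\,u_2(y)\,u_3(y-x)\,e^{2\pi iB(x,y)/p}$$
where $B$ is bilinear. This solves, in qualitative form, Austin's inverse problem for this directional Gowers norm over finite fields. Versions for groups of bounded exponent and for quasirandom groups are obtained as well.
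\end{abstract}
\maketitle

\section{Introduction}

In [As] Assani proved the almost everywhere convergence of the averages
$$\frac1{N^2}\sum_{n,m=1}^Nf_1(T_1^nx)f_2(T_2^mx)f_3(T_3^{n+m}x)$$
for three unrelated measure preserving transformations. His main lemma is about arbitrary bounded sequences. By Parseval's identity, the average of $a_nb_mc_{n+m}$ is small as soon as the Fourier coefficients of one sequence are uniformly small. So the three sequences behave independently once the Kronecker factor has been removed.

We use this idea on a different question: which functions of two variables correlate with such a product? Let $G$ be a finite group. We write $\E$ for averages, and call a function $1$-bounded if its modulus is at most one. For $f:G\times G\to\C$ put
$$K_h(x,y)=f(x,y)\overline{f(hx,hy)},$$
$$\|f\|_*^8=\E_{h,x,x',y,y'}\,K_h(x,y)\overline{K_h(x',y)}\,\overline{K_h(x,y')}K_h(x',y').$$
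When $G$ is abelian this is the average of $f$ along the cubes with edges $(h_1,0)$, $(0,h_2)$, $(h_3,h_3)$. It is a finite version of a seminorm of Host [H], and it controls the number of axis parallel squares in a subset of $G\times G$.

Austin [Au1] posed the inverse problem for directional norms. He studied the functions whose norm is exactly one, or very close to one. In [Au2] he treated an ergodic counterpart of the case of three directions, for $\Z^2$ actions and after passing to an extension. Mili\'cevi\'c [M] and Leng [L] proved inverse theorems when the directions are the coordinate subgroups and copies of the whole group. These do not cover $\|\cdot\|_*$, whose three directions are pairwise independent but linearly dependent. The problem for this norm over $\F_p^n$ is raised in [G] and [P]. To our knowledge it has remained open even without any bounds.

\begin{theorem}
For every prime $p$ and every $\delta>0$ there is $\epsilon>0$ with the following property. Let $n\geq1$ and let $f$ be a $1$-bounded function on $\F_p^n\times\F_p^n$ with $\|f\|_*\geq\delta$. Then there are $1$-bounded functions $u_1,u_2,u_3$ and a bilinear form $B$ on $\F_p^n$ such that
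$$\big|\E_{x,y}\,f(x,y)\,u_1(x)u_2(y)u_3(y-x)\,e^{2\pi iB(x,y)/p}\big|\geq\epsilon .$$
\end{theorem}

By the Cauchy--Schwarz inequality the left side is always at most $\|f\|_*$, so the theorem characterizes the functions of large norm. Our proof uses ultraproducts and gives no explicit $\epsilon$. It does not cover cyclic groups of large order, where nilsequences are expected to appear.

The proof does not need the group to be commutative. Let $\T$ be the unit circle. A \emph{cocycle} on a group $H$ is a map $\sigma:H\times H\to\T$ such that
\begin{equation}\label{coc}
\sigma(a,b)\sigma(ab,c)=\sigma(a,bc)\sigma(b,c).
\end{equation}
We denote by $\iota(f)$ the supremum of
\begin{equation}\label{iota}
\frac1{|G|^2}\Big|\sum_{x,y\in H}f(gx,gyk)\,u_1(x)u_2(y)u_3(x^{-1}y)\,\sigma(x,x^{-1}y)\Big|
\end{equation}
over all subgroups $H$ of $G$, all $g,k\in G$, all cocycles $\sigma$ on $H$ and all $1$-bounded $u_i$. A group is $D$-quasirandom if its nontrivial irreducible representations have dimension at least $D$.

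\begin{theorem}
Let $G$ be a finite group and $f$ a $1$-bounded function on $G\times G$ with $\|f\|_*\geq\delta>0$.
\begin{enumerate}
\item[(i)] If the exponent of $G$ divides $\ell$, then $\iota(f)\geq\epsilon(\delta,\ell)>0$.
\item[(ii)] If $G$ is $D$-quasirandom with $D\geq D(\delta)$, then there are a cocycle $\sigma$ on $G$ and $1$-bounded functions $u_i$ such that
$$\big|\E_{x,y}\,f(x,y)\,u_1(x)u_2(y)u_3(x^{-1}y)\,\sigma(x,x^{-1}y)\big|\geq\epsilon(\delta)>0.$$
\end{enumerate}
\end{theorem}

We record two consequences. The first describes the functions that can affect a count of squares.

\begin{corollary}
Let $f_0,f_1,f_2,f_3$ be $1$-bounded functions on $\F_p^n\times\F_p^n$ with
$$\big|\E_{x,y,d}\,f_0(x,y)f_1(x+d,y)f_2(x,y+d)f_3(x+d,y+d)\big|\geq\delta .$$
Then $f_0$ satisfies the conclusion of theorem 1.
\end{corollary}

The second says that any bias in the identity \eqref{coc} comes from a true cocycle.

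\begin{corollary}
Let $\delta>0$, and let $G$ be either $\F_p^n$ or a $D$-quasirandom group with $D$ large in terms of $\delta$. Let $\tau$ be a $1$-bounded function on $G\times G$ with
$$\big|\E_{a,b,c}\,\tau(a,b)\tau(ab,c)\overline{\tau(a,bc)\tau(b,c)}\big|\geq\delta .$$
Then $|\E_{a,b}\,\tau(a,b)\sigma(a,b)u_1(a)u_2(ab)u_3(b)|\geq\epsilon$ for some cocycle $\sigma$ and some $1$-bounded $u_i$. Here $\epsilon>0$ depends only on $\delta$ and, in the first case, on $p$.
\end{corollary}

The proof first removes the Kronecker factor by passing to subgroups. In the limit, the diagonals of $f$ then generate an algebra graded by $G$, whose product is defined for almost every pair of degrees. Assani's estimate makes two-sided multiplication in this algebra a compact operator. This yields a minimal projection, and the structure constants of the corresponding corner form a cocycle.

Several other ingredients are borrowed. Keeping only the compact part of a family of functions goes back to Furstenberg and Zimmer. Completing a generic product by means of multiplication operators imitates Weil's group chunk theorem. The passage from a minimal idempotent to a cocycle is classical in Clifford theory. Related inverse theorems for approximate representations and for partial associativity are in [GH] and [GL].

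\section{Proof of theorem 1}

The lemmas of this section hold for arbitrary finite groups. For $q:G\to\C$ and an irreducible unitary representation $\pi$ of dimension $d_\pi$ we put
$$\hat q(\pi)=\E_h\,q(h)\pi(h),\qquad M(q)=\max_{\pi\neq1}\|\hat q(\pi)\|,$$
where $\|\cdot\|$ is the operator norm. We begin with the form that lemma 1 of [As] takes on a finite group.

\begin{lemma}
If $u$ has mean zero, then $|\E_{x,h}\,u(x)v(hx)q(h)|\leq M(q)\|u\|_2\|v\|_2$.
\end{lemma}
\begin{proof}
On the functions of mean zero, the operator $u\mapsto\E_h\,q(h)u(h^{-1}\,\cdot)$ is unitarily equivalent to a direct sum of matrices $\hat q(\pi)$ with $\pi\neq1$.
\end{proof}

Let $f$ be $1$-bounded. We regard $K_h$ as an integral operator on $L^2(G)$, with the uniform probability measure. For $m\geq2$ put
$$q_m(h)=q_m[f](h)=\Tr\,(K_hK_h^*)^m,\qquad Q(f)=\sum_{m\geq2}2^{-m}\,\E_h\,q_m(h).$$
The squares of the singular values of $K_h$ have sum at most one. Hence $q_m\leq q_2\leq1$ and $q_3\geq q_2^2$. Since $\E\,q_2=\|f\|_*^8$, we get
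\begin{equation}\label{Q}
\tfrac14\|f\|_*^8\leq Q(f)\leq\tfrac12\|f\|_*^8,\qquad \E\,q_3\geq\|f\|_*^{16}.
\end{equation}
The next lemma will allow us to remove the Kronecker factor.

\begin{lemma}
Let $\pi\neq1$ be irreducible with kernel $N$, and let $m\geq2$. Then $\|\hat q_m(\pi)\|\leq1/d_\pi$. Moreover there is a $1$-bounded $f'$ on $N\times N$ with
$$\iota(f')\leq[G:N]^2\,\iota(f),\qquad Q(f')\geq Q(f)+2^{-m}\|\hat q_m(\pi)\|.$$
\end{lemma}
\begin{proof}
For $j\geq2$ consider the function $Z=\prod_{i=1}^jf(x_i,y_i)\overline{f(x_{i+1},y_i)}$ on $G^{2j}$, where $x_{j+1}=x_1$. Then $q_j(h)$ is the inner product of $Z$ with its diagonal translate by $h$. So $q_j$ is positive definite, and all its Fourier coefficients are positive semidefinite. The inversion formula reads
$$q_j(h)=\sum_\rho d_\rho\Tr\big(\hat q_j(\rho)\rho(h)^*\big).$$
Taking $h=1$ gives the first assertion. Averaging over $h\in N$ keeps exactly the $\rho$ that are trivial on $N$, so
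\begin{equation}\label{inc}
\E_{h\in N}\,q_j(h)\geq\E_{h\in G}\,q_j(h)+\|\hat q_j(\pi)\|.
\end{equation}

For $g,k\in G$ put $f_{g,k}(x,y)=f(gx,gyk)$ on $N\times N$. By \eqref{iota} we have $\iota(f_{g,k})\leq[G:N]^2\iota(f)$. Let $h\in N$. The block of $K_h$ on $gN\times gkN$ is the kernel attached to $f_{g,k}$ and $g^{-1}hg$. Give each coset its uniform probability measure. Then $q_j(h)$ is an average of traces of products of $2j$ blocks or adjoints of blocks. H\"older's inequality for Schatten norms and the inequality of arithmetic and geometric means give
$$q_j[f](h)\leq\E_{g,k}\,q_j[f_{g,k}](g^{-1}hg).$$
We average over $h\in N$, use \eqref{inc}, and sum over $j$ with weights $2^{-j}$. One of the $f_{g,k}$ is then a suitable $f'$.
\end{proof}

We also need the known stability of the cocycle identity (compare [Au1]). The proof below combines the self-correction argument of [BLR] with averaging.

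\begin{lemma}
Let $H$ be a finite group, $\sigma:H\times H\to\T$ and $\epsilon<1/100$. Suppose that the average over $a,b,c$ of the distance between the two sides of \eqref{coc} is at most $\epsilon$. Then $\E|\sigma-\sigma'|\leq60\epsilon$ for some cocycle $\sigma'$.
\end{lemma}
\begin{proof}
On the group of monomial unitary matrices indexed by $H$, the distance $d(U,U')=\E_c\|U\delta_c-U'\delta_c\|$ is invariant on both sides. So is $\bar d(U,U')=\min_{z\in\T}d(U,zU')$. Put $U_s\delta_c=\sigma(s,c)\delta_{sc}$. The hypothesis says that
$$\E_{s,t}\,d(U_sU_t,\sigma(s,t)U_{st})\leq\epsilon .$$
Fix $a$. On average over $s,t$, both $U_{as}^{-1}U_{at}$ and $U_s^{-1}U_t$ are within $\epsilon$ of $U_{s^{-1}t}$ for $\bar d$. So for a suitable $s$ the matrix $U'_a=U_{as}U_s^{-1}$ satisfies $\E_t\,\bar d(U'_aU_t,U_{at})\leq2\epsilon$. It follows that $\bar d(U'_aU'_b,U'_{ab})\leq6\epsilon$ for all $a,b$. After multiplying each $U'_a$ by a scalar we also have $\E_a\,d(U'_a,U_a)\leq3\epsilon$.

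Choose $\tau(a,b)\in\T$ with $d(U'_aU'_b,\tau(a,b)U'_{ab})\leq6\epsilon$. Then $\E|\tau-\sigma|\leq16\epsilon$. By associativity, $\tau$ satisfies \eqref{coc} everywhere up to $24\epsilon$. Thus its coboundary is $e^{i\kappa}$ with $\kappa$ real and $|\kappa|\leq40\epsilon$. The coboundary of $\kappa$ takes values in $2\pi\Z$ and is bounded by $200\epsilon$, so it vanishes. Averaging this identity over its last variable shows that $\kappa$ is the coboundary of $\nu(a,b)=-\E_c\,\kappa(a,b,c)$. Take $\sigma'=\tau e^{-i\nu}$.
\end{proof}

Until the end of lemma 8 we fix finite groups $G_n$ and $1$-bounded functions $f_n$ on $G_n\times G_n$ such that
\begin{equation}\label{hyp}
\liminf_n\|f_n\|_*>0,\qquad\lim_nM(q_m[f_n])=0\quad\text{for every }m\geq2.
\end{equation}
Let $G$ now be the ultraproduct of the $G_n$ along a nonprincipal ultrafilter, and let $f$ be the ultralimit of the $f_n$. Each $G^j$ carries the Loeb probability measure. We use the following standard facts (see [ES], [BT]).
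\begin{itemize}
\item A measurable set is approximated from inside by internal sets, that is, by ultraproducts of subsets.
\item A bounded measurable function is a.e. an ultralimit of functions with the same bound. Its integral is the ultralimit of their averages.
\item Ultraproducts of bijections preserve the measure.
\item Fubini's theorem holds on $G^i\times G^j=G^{i+j}$. In particular almost every section of a measurable function is measurable.
\end{itemize}

We consider elements of $L^2(G)$ marked with a \emph{degree} in $G$. If $\xi$ has degree $a$, $\zeta$ has degree $b$, and one of them is bounded, we put
$$(\xi\circ\zeta)(x)=\xi(x)\zeta(xa),\qquad\xi^*(x)=\overline{\xi(xa^{-1})}.$$
These have degrees $ab$ and $a^{-1}$. They are the product and the adjoint of weighted shifts, so $\circ$ is associative and
$$\langle\xi\circ\zeta,\eta\rangle=\langle\zeta,\xi^*\circ\eta\rangle=\langle\xi,\eta\circ\zeta^*\rangle$$
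whenever the products are defined.

A \emph{field} is a function $\phi_c(x)$ in $L^2(G^2)$, where $\phi_c$ is given the degree $c$. Its adjoint is the field $c\mapsto(\phi_{c^{-1}})^*$. For $r\geq1$, $c\in G$ and $\theta\in G^{2r-1}$ we define the \emph{word}
$$w^r_{c,\theta}(x)=\prod_{i=1}^rf(x_{2i-2},x_{2i-1})\overline{f(x_{2i},x_{2i-1})}$$
of degree $c$, where $x_0=x$, $x_{2r}=xc$, and $x_j=x\theta_j$ for $0<j<2r$. Let $\cE$ be the set of fields
\begin{equation}\label{field}
\phi_c=\int\lambda(c,\theta)\,w^r_{c,\theta}\,d\theta,
\end{equation}
with $r\geq1$ and $\lambda$ measurable and $1$-bounded. Adjoints and products of words are words. Hence $\cE$ is closed under adjoints, and if $\phi,\psi\in\cE$ and $\lambda$ is $1$-bounded, then $\cE$ contains the field
\begin{equation}\label{prod}
c\mapsto\int\lambda(c,a)\,\phi_a\circ\psi_{a^{-1}c}\,da .
\end{equation}

\begin{lemma}
There is a countable set $\cE_0\subset\cE$, closed under adjoints, with the following properties. Let $E_c$ be the closed span of $\{\phi_c:\phi\in\cE_0\}$, and let $P_c$ be the orthogonal projection onto $E_c$.
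\begin{enumerate}
\item[(i)] If $\phi\in\cE$, then $\phi_c\in E_c$ for a.e. $c$.
\item[(ii)] Let $\rho$ be a field with $\rho_c\perp E_c$ for a.e. $c$. Then $\langle w^r_{c,\theta},\rho_c\rangle=0$ for a.e. $(c,\theta)$. If $\phi,\psi\in\cE$, then $\langle\phi_a\circ\psi_b,\rho_{ab}\rangle=0$ for a.e. $(a,b)$.
\item[(iii)] For some $\phi,\psi\in\cE_0$ we have $P_{ab}(\phi_a\circ\psi_b)\neq0$ on a set of pairs $(a,b)$ of positive measure.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $r$ and work on $G_n$. The operator $W_c\lambda=\E_\theta\,\lambda(\theta)w^r_{c,\theta}$ has Hilbert--Schmidt norm at most one. Let $\xi_{1,c},\xi_{2,c},\dots$ be an orthonormal eigenbasis of $W_cW_c^*$, listed by decreasing eigenvalue and continued by zeros. Each $W_c^*\xi_{j,c}$ is $1$-bounded, so the ultralimit of $c\mapsto W_cW_c^*\xi_{j,c}$ is in $\cE$. Let $\cE_0$ consist of these fields, for all $r$ and $j$, and of their adjoints.

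If $\lambda$ is $1$-bounded, discarding the singular values below $\epsilon$ gives
$$\Big\|W_c\lambda-\sum_{j\leq\epsilon^{-2}}\gamma_j\,W_cW_c^*\xi_{j,c}\Big\|_2\leq\epsilon$$
with $|\gamma_j|\leq\epsilon^{-2}$. This passes to the ultralimit for a.e. $c$, and $\epsilon$ is arbitrary.

(ii) Choose $\lambda$ of modulus one with $\lambda(c,\theta)\langle w^r_{c,\theta},\rho_c\rangle\geq0$. By (i) the field \eqref{field} is orthogonal to $\rho$. So $\int|\langle w^r_{c,\theta},\rho_c\rangle|\,d\theta\,dc=0$. The second assertion follows in the same way from \eqref{prod}.

(iii) For $\xi$ of degree $1$ put $\tr\xi=\int\xi$. This is invariant under cyclic permutations of a product, and $\tr(\xi\circ\zeta)=\langle\xi,\zeta^*\rangle$. With $c=(ab)^{-1}$, expanding the square shows that
$$\int\big|\tr(w^1_{a,\theta}\circ w^1_{b,\theta'}\circ w^1_{c,\theta''})\big|^2\,da\,db\,d\theta\,d\theta'\,d\theta''$$
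is the ultralimit of $\E\,q_3[f_n]$. It is positive by \eqref{Q} and \eqref{hyp}.

For fixed $b,\theta',\theta''$, the adjoint of the product of the last two words is a field in $a$. By (ii) it cannot be orthogonal to $E_a$ almost everywhere. So we can replace the first word by $\phi_a$ for some $\phi\in\cE_0$, and the trace is still nonzero on a set of positive measure. We do the same with the second word and then with the third. The result is that $\langle\phi_a\circ\psi_b,(\eta_c)^*\rangle$ is not a.e. zero for some $\phi,\psi,\eta\in\cE_0$. Since $(\eta_c)^*\in E_{ab}$, this proves (iii).
\end{proof}

The Gram--Schmidt process gives fields $v_1,v_2,\dots$ such that the nonzero $v_{j,c}$ form an orthonormal basis of $E_c$. Each $v_{j,c}$ is a finite linear combination of the $\phi_c$, $\phi\in\cE_0$. A family of operators between the spaces $E_c$ is called measurable if its matrix entries in these bases are measurable. For $\phi,\psi\in\cE_0$ we define measurable families of contractions
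$$L_\phi(a,b):E_b\to E_{ab},\qquad\zeta\mapsto P_{ab}(\phi_a\circ\zeta),$$
$$R_\psi(b,c):E_b\to E_{bc},\qquad\zeta\mapsto P_{bc}(\zeta\circ\psi_c).$$
Their adjoints are $L_{\phi^*}(a^{-1},ab)$ and $R_{\psi^*}(bc,c^{-1})$. The next lemma is the place where lemma 1 is used.

\begin{lemma}
Let $\phi,\psi\in\cE_0$. For a.e. $(a,b,c)$ we have
$$R_\psi(ab,c)L_\phi(a,b)=L_\phi(a,bc)R_\psi(b,c),$$
and this operator has Hilbert--Schmidt norm at most one.
\end{lemma}
\begin{proof}
Let $\xi,\eta\in\cE_0$. Fix $c$ and apply lemma 4(ii) to the field
$$\rho_s=(1-P_s)\big(\eta_{sc}\circ(\psi_c)^*\big).$$
For a.e. $(a,b,c)$ we obtain
$$\langle P_{ab}(\phi_a\circ\xi_b)\circ\psi_c,\eta_{abc}\rangle=\langle\phi_a\circ\xi_b\circ\psi_c,\eta_{abc}\rangle .$$
As $\cE_0$ is countable, the first operator in the statement is a.e. equal to $\zeta\mapsto P_{abc}(\phi_a\circ\zeta\circ\psi_c)$. The symmetric argument, with $a$ fixed, gives the same formula for the second.

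We claim that for $\xi,\xi',\eta,\eta'\in\cE_0$ and a.e. $(a,b,s)$,
\begin{equation}\label{ind}
\int\eta_s(x)\overline{\eta'_s(x)}\;\overline{\xi_b(xa)}\xi'_b(xa)\,dx=\langle\eta_s,\eta'_s\rangle\,\langle\xi'_b,\xi_b\rangle .
\end{equation}
To see this, work on $G_n$, with $\eta$ and $\eta'$ of the form \eqref{field} and of lengths $r$ and $r'$. Let $u$ have mean zero. We apply the Cauchy--Schwarz inequality, expand the square with the two copies of $x$ written as $x$ and $hx$, and use lemma 1:
\begin{align*}
\E_{a,s}\big|\E_x\,\eta_s(x)\overline{\eta'_s(x)}u(xa)\big|^2
&\leq\E_{a,s,\theta,\theta'}\big|\E_x\,w^r_{s,\theta}(x)\overline{w^{r'}_{s,\theta'}(x)}u(xa)\big|^2\\
&=\E_{h,y}\,q_{r+r'}(h)\,u(y)\overline{u(hy)}\\
&\leq M(q_{r+r'})\|u\|_2^2 .
\end{align*}
Take for $u$ the function $\overline{\xi_b}\xi'_b$ minus its mean, and average over $b$. The right side tends to zero by \eqref{hyp}, which proves \eqref{ind}.

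Put $s=abc$. By \eqref{ind}, for a.e. $(a,b,c)$ the functions
$$x\mapsto v_{i,s}(x)\overline{v_{j,b}(xa)},$$
formed with the nonzero basis vectors, are orthonormal in $L^2(G)$. The matrix entries $\langle\phi_a\circ v_{j,b}\circ\psi_c,v_{i,s}\rangle$ are the coefficients in this system of the single $1$-bounded function $x\mapsto\phi_a(x)\psi_c(xab)$. Bessel's inequality finishes the proof.
\end{proof}

We now pass from almost every degree to every degree. For each $a\in G$ let $\cL_a$ be the space of bounded measurable families $X(b):E_b\to E_{ab}$, taken modulo null sets, such that
\begin{equation}\label{comm}
X(bc)R_\psi(b,c)=R_\psi(ab,c)X(b)\quad\text{for all }\psi\in\cE_0\text{ and a.e. }(b,c).
\end{equation}
Composition gives $\cL_a\cL_{a'}\subset\cL_{aa'}$ for all $a,a'$. Since $\cE_0$ is closed under adjoints, $\cL_a^*=\cL_{a^{-1}}$. The condition \eqref{comm} is closed in the weak-$*$ topology, as one sees by integrating its matrix entries against bounded functions of $(b,c)$. Thus $\cL_1$ is a von Neumann algebra of decomposable operators on the direct integral of the $E_b$.

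From now on $\phi$ and $\psi$ are the fields of lemma 4(iii), and $L_a$ denotes the family $L_\phi(a,\cdot)$. By lemma 5 we have $L_a\in\cL_a$ for a.e. $a$.

\begin{lemma}
There is a projection $e\in\cL_1$ such that $e\cL_1e=\C e$, and such that $eL_a\neq0$ for a set of $a$ of positive measure.
\end{lemma}
\begin{proof}
Define positive operators on $E_s$ by
$$A(s)=\int L_\phi(a,a^{-1}s)L_\phi(a,a^{-1}s)^*\,da,$$
$$A'(s)=\int R_\psi(sc^{-1},c)R_\psi(sc^{-1},c)^*\,dc .$$
Then $A\in\cL_1$. By \eqref{comm} and its adjoint form, $A'$ commutes a.e. with each element of $\cL_1$. By lemma 5, for a.e. $s$ the product $A(s)A'(s)$ is the integral over $(a,c)$ of $YY^*$, where
$$Y=L_\phi(a,a^{-1}s)R_\psi(a^{-1}sc^{-1},c).$$
So it has trace at most one, and is compact.

This product is nonzero for a set of $s$ of positive measure. Indeed, the vector $P_s(\phi_a\circ\psi_{a^{-1}s})$ lies in the ranges of both $L_\phi(a,a^{-1}s)$ and $R_\psi(a,a^{-1}s)$. Since $E_s$ is separable, for a.e. $a$ it is orthogonal to both $\ker A(s)$ and $\ker A'(s)$. If $A(s)A'(s)=0$ such a vector must vanish, and lemma 4(iii) gives the claim.

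Hence for a small $\epsilon>0$ the spectral projection $e_1=\mathbf 1_{[\epsilon,\infty)}(A)\in\cL_1$ has the following property. The positive operator $e_1(s)A'(s)$ is compact for a.e. $s$, and it is nonzero on a set of positive measure.

Let $T\in e_1\cL_1e_1$ be self-adjoint. We show that $T$ has an eigenvalue on the range of $e_1$. Choose $s$ such that $e_1(s)A'(s)$ is compact, nonzero, and commutes with $T(s)$. We also ask that for a.e. $c$ the operator $R_\psi(sc^{-1},c)^*$ intertwine $T(s)$ with $T(sc^{-1})$, and $e_1(s)$ with $e_1(sc^{-1})$. In a finite dimensional eigenspace of $e_1(s)A'(s)$ we find $\zeta$ and $\gamma$ with
$$e_1(s)\zeta=\zeta,\qquad T(s)\zeta=\gamma\zeta,\qquad A'(s)\zeta\neq0 .$$
By the last condition, $R_\psi(sc^{-1},c)^*\zeta\neq0$ for a set of $c$ of positive measure. For almost all these $c$ this vector lies in the range of $e_1(sc^{-1})$, and it is an eigenvector of $T(sc^{-1})$ with the same eigenvalue $\gamma$. Therefore $\mathbf 1_{\{\gamma\}}(T)e_1\neq0$ in $\cL_1$.

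If $e_1\cL_1e_1$ had no minimal projection, a maximal abelian self-adjoint subalgebra of it would be nonatomic. It would then contain a self-adjoint element without eigenvalues. So there is a minimal projection $e\leq e_1$, and $e\cL_1e=\C e$. Finally,
$$\int eL_aL_a^*e\,da=eAe\geq\epsilon e\neq0 .\qedhere$$
\end{proof}

\begin{lemma}
There exist an internal subgroup $H$ of finite index in $G$, a set $S\subset H$ of positive measure, an element $k\in G$, functions $\zeta_t(x),\zeta'_t(x)$ in $L^2(H\times G)$, and measurable maps $\mu:S\to(0,1]$ and $\sigma:H\times H\to\T$ with the following properties. The identity \eqref{coc} holds a.e. on $H^3$, and for a.e. $(s,t)\in S\times H$,
\begin{equation}\label{main}
\int\phi_{sk}(x)\,\zeta'_t(xsk)\,\overline{\zeta_{st}(x)}\,dx=\mu(s)\sigma(s,t).
\end{equation}
\end{lemma}
\begin{proof}
Let $H$ be the set of $a$ with $e\cL_ae\neq0$. If $X\in e\cL_ae$ is nonzero, then $X^*X$ and $XX^*$ are positive multiples of $e$ by lemma 6. So a positive multiple $V$ of $X$ satisfies $V^*V=VV^*=e$. We call such a $V$ a unit of degree $a$. Every $Y\in e\cL_ae$ equals $V(V^*Y)$, which is a scalar multiple of $V$. Products and adjoints of units are units. Thus $H$ is a subgroup, and two units of the same degree differ by a factor in $\T$.

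The positive element $\int L_a^*eL_a\,da$ of $\cL_1$ is nonzero, and so is its square. Hence $eL_aL_k^*e\neq0$ for a set of $(a,k)$ of positive measure. By Fubini's theorem we can fix $k$ with $L_k\in\cL_k$, and a set $S$ of positive measure, such that $eL_{sk}L_k^*e$ is a nonzero element of $e\cL_se$ for all $s\in S$. For these $s$ we write
$$eL_{sk}L_k^*e=\mu(s)V_s,$$
where $0<\mu(s)\leq1$ and $V_s$ is a unit.

We have $S\subset H$, and $S$ contains an internal set $S'$ of positive measure. In a finite group, a symmetric set of density $\beta$ containing $1$ generates its subgroup in $O(1/\beta)$ steps. So the group generated by $S'$ is internal and of finite index. As $H$ is a finite union of its cosets, the same is true of $H$.

Choosing translates greedily, we find $t_0=1,t_1,t_2,\dots$ in $H$ such that the sets $St_i$ cover $H$ up to a null set. Fix units $U_i$ of degree $t_i$, with $U_0=e$. Extend $V$ by $V_s=V_{st_i^{-1}}U_i$, where $i$ is the first index with $s\in St_i$. For a.e. $(s,t)\in H^2$ we can now define $\sigma(s,t)\in\T$ by
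$$V_sV_t=\sigma(s,t)V_{st}.$$
Associativity gives \eqref{coc} almost everywhere. The numbers $\mu(s)^2$ and $\sigma(s,t)$ are coefficients of multiples of $e$, and can be computed with the faithful functional $T\mapsto\sum_j2^{-j}\int\langle T(b)v_{j,b},v_{j,b}\rangle\,db$. It follows that $\mu$, the family $(s,b)\mapsto V_s(b)$, and $\sigma$ are measurable.

By Fubini's theorem we can fix $b$ with $e(b)\neq0$ such that $t\mapsto V_t(b)$ is measurable, $V_t(b)$ maps $e(b)E_b$ isometrically onto $e(tb)E_{tb}$ for a.e. $t$, and the two displayed identities above hold on the fibres $E_{tb}$ and $E_b$ respectively for a.e. $(s,t)$. Take a unit vector $\zeta\in e(b)E_b$ and put
$$\zeta_t=V_t(b)\zeta,\qquad\zeta'_t=L_\phi(k,k^{-1}tb)^*\zeta_t .$$
For a.e. $(s,t)\in S\times H$ we obtain
$$\langle\phi_{sk}\circ\zeta'_t,\zeta_{st}\rangle=\mu(s)\langle V_s(tb)\zeta_t,\zeta_{st}\rangle=\mu(s)\sigma(s,t),$$
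which is \eqref{main}.
\end{proof}

\begin{lemma}
If \eqref{hyp} holds, then $\iota(f_n)$ does not tend to zero.
\end{lemma}
\begin{proof}
The group $H$ is an ultraproduct of subgroups $H_n\leq G_n$ of bounded index. The map $\sigma$ is a.e. an ultralimit of maps $H_n\times H_n\to\T$, whose average error in \eqref{coc} has ultralimit zero. By lemma 3, after changing $\sigma$ on a null set, we may assume that it is an ultralimit of cocycles.

Multiply \eqref{main} by $\overline{\sigma(s,t)}$ and integrate over $S\times H$. The result is positive. Write $\Phi(x,y)=\phi_{x^{-1}y}(x)$. We replace the variable of integration in \eqref{main} by $gx$, with $g\in G$ and $x\in H$, and we put $y=xs$ and $z=xst$. By \eqref{coc},
$$\sigma(s,t)=\sigma(x,x^{-1}y)\,\sigma(y,y^{-1}z)\,\overline{\sigma(x,x^{-1}z)}.$$
When $g$ and $z$ are fixed, $\zeta_{x^{-1}z}(gx)$ depends only on $x$, and $\zeta'_{y^{-1}z}(gyk)$ depends only on $y$. So for suitable $g$ and $z$ we find $u_1,u_2\in L^2(H)$ such that, with $u_3=\mathbf 1_S$,
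\begin{equation}\label{cor}
\int_{H\times H}\Phi(gx,gyk)\,u_1(x)u_2(y)u_3(x^{-1}y)\,\overline{\sigma(x,x^{-1}y)}\,dx\,dy\neq0 .
\end{equation}
By truncation and scaling we may take $u_1$ and $u_2$ to be $1$-bounded.

In \eqref{field} substitute $\theta_j=c\vartheta_j$. Every factor of the word except the first then depends only on $y=xc$ and on $\vartheta$. Hence
$$\Phi(x,y)=\int f(x,y\vartheta_1)\,\alpha_\vartheta(y)\,\beta_\vartheta(x^{-1}y)\,d\vartheta$$
with $\alpha_\vartheta$ and $\beta_\vartheta$ $1$-bounded. Fixing a suitable $\vartheta$, we get \eqref{cor} with $f$ in place of $\Phi$, with $k\vartheta_1$ in place of $k$, and with new $1$-bounded functions $u_2$ and $u_3$. We write the $u_i$ as ultralimits. Since the conjugate of a cocycle is a cocycle, the ultralimit of $\iota(f_n)$ is positive.
\end{proof}

\vskip1ex
\noindent{\bfseries End of the proof of theorem 1}
\vskip1ex

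Consider all $1$-bounded functions on $G\times G$, where $G$ ranges over the finite vector spaces over $\F_p$. Put
$$Q_0=\lim_{\epsilon\to0}\ \sup\{Q(f):\iota(f)\leq\epsilon\}.$$
Suppose that $Q_0>0$. Choose $f_n$ with $\iota(f_n)\to0$ and $Q(f_n)\to Q_0$. The first condition in \eqref{hyp} holds by \eqref{Q}.

If the second condition failed, there would be $m\geq2$, $\beta>0$ and, along a subsequence, characters $\pi_n\neq1$ with $\|\hat q_m[f_n](\pi_n)\|\geq\beta$. Their kernels have index $p$. Lemma 2 would give functions $f'_n$ with
$$\iota(f'_n)\leq p^2\iota(f_n)\to0,\qquad\liminf_nQ(f'_n)\geq Q_0+2^{-m}\beta,$$
against the definition of $Q_0$. So \eqref{hyp} holds, and this contradicts lemma 8. Therefore $Q_0=0$. By \eqref{Q}, the condition $\|f\|_*\geq\delta$ then implies $\iota(f)>\epsilon$ for some $\epsilon=\epsilon(\delta,p)>0$.

It remains to identify the cocycles on a subspace $H$, which we now write additively. The map $\sigma(s,t)\overline{\sigma(t,s)}$ is an alternating bicharacter. With $\omega=e^{2\pi i/p}$, it equals $\omega^{B(s,t)-B(t,s)}$ for some bilinear form $B$. The cocycle $\sigma\omega^{-B}$ is symmetric, so it defines an abelian extension of $H$ by $\T$. This extension splits because $\T$ is divisible. Hence for some $u:H\to\T$,
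$$\sigma(x,y-x)=u(x)u(y-x)\overline{u(y)}\;\omega^{B(x,y)-B(x,x)}.$$
We insert this in \eqref{iota}, and absorb every factor except $\omega^{B(x,y)}$ into the $u_i$. We extend the $u_i$ to $G$ by zero and extend $B$ bilinearly. Finally we remove $g$ and $k$ by translating $x$ and $y$. This changes $B(x,y)$ only by a function of $x$ and a function of $y$. Theorem 1 is proved.

\section{Proof of Theorem 2}

Both parts rest on lemma 8. They differ in the way \eqref{hyp} is obtained.

\vskip1ex
\noindent{\bfseries The case of bounded exponent}
\vskip1ex

The groups whose exponent divides $\ell$ form a class closed under taking subgroups. We define $Q_0$ for this class and repeat the argument above. The only property of $\F_p^n$ used to prove $Q_0=0$ was that $\ker\pi_n$ has bounded index.

Now $\|\hat q_m(\pi_n)\|\geq\beta$ forces $d_{\pi_n}\leq1/\beta$ by lemma 2. By Burnside's theorem, a subgroup of $GL_d(\C)$ whose exponent divides $\ell$ has order at most $\ell^{d^3}$. So the index of $\ker\pi_n$ is again bounded. Thus $Q_0=0$, and (i) follows from \eqref{Q}.

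\vskip1ex
\noindent{\bfseries The quasirandom case}
\vskip1ex

Suppose that (ii) fails for some $\delta$. Then there are $D_n$-quasirandom groups $G_n$ with $D_n\to\infty$, and $1$-bounded $f_n$ with $\|f_n\|_*\geq\delta$, for which the supremum $\epsilon_n$ of the correlations in (ii) tends to zero. By lemma 2 we have $M(q_m[f_n])\leq1/D_n$, so \eqref{hyp} holds.

A proper subgroup of $G_n$ has index greater than $D_n$, as its permutation representation shows. Its contribution to \eqref{iota} is therefore at most $D_n^{-2}$. When $H=G_n$, the elements $g$ and $k$ can be removed from \eqref{iota} by a change of variables, because \eqref{coc} gives
$$\sigma(hx,c)=\sigma(x,c)\,\sigma(h,xc)\,\overline{\sigma(h,x)},\qquad
\sigma(x,ch)=\sigma(x,c)\,\sigma(xc,h)\,\overline{\sigma(c,h)}.$$
Hence $\iota(f_n)\leq\max(\epsilon_n,D_n^{-2})\to0$. This contradicts lemma 8.

\section{Proof of the Corollaries}

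\subsection{Corollary 1}
Replace $(x,y,d)$ by $(x+t_1+t_3,\ y+t_2+t_3,\ -t_1-t_2-t_3)$ and average over $x,y,t_1,t_2,t_3$. For $i=1,2,3$ the factor $f_i$ does not depend on $t_i$. Three applications of the Cauchy--Schwarz inequality remove these factors and give $\|f_0\|_*\geq\delta$. Theorem 1 now applies.

\subsection{Corollary 2}
Put $f(x,y)=\tau(x,x^{-1}y)$. With $x=a$, $y=ab$ and $z=abc$, the hypothesis becomes
$$\big|\E_x\,\E_{y,z}\,K_{x^{-1}}(y,z)\,f(x,y)\overline{f(x,z)}\big|\geq\delta .$$
The inner average is bounded by the operator norm of $K_{x^{-1}}$, which is at most $q_2(x^{-1})^{1/4}$. So $\|f\|_*^8\geq\delta^4$. In the quasirandom case the conclusion is theorem 2(ii). For $\F_p^n$ it follows from theorem 1, since $\omega^{B(a,a+b)}=\omega^{B(a,a)}\omega^{B(a,b)}$ and $\omega^B$ is a cocycle.

\end{document}
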